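\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,dsfont}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\1{\mathds{1}}
\def\lam{\lambda}
\def\Lam{\Lambda}
\def\fg{\mathfrak{g}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\fm{\mathfrak{m}}
\def\fw{\mathfrak{w}}
\def\FF{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\CC{\mathcal{C}}
\def\ZZ{\mathcal{Z}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\hat{\widehat}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\spn}{\operatorname{span}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{corollary}[lem]{Corollary}

\begin{document}

\title{Spectrality and multi-tiling by polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
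A polytope $\Omega\subset\R^d$ may have an orthogonal basis of exponentials
and still fail to tile the space by translations. We prove that such a
polytope always multi-tiles: its translates along some lattice cover almost
every point the same number of times. This holds in every dimension, and
$\Omega$ need not be convex or connected. More precisely, a polytope, or a
convex body, multi-tiles along a lattice if and only if it admits an
orthogonal system of exponentials of positive density.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\Omega\subset\R^d$ be a bounded set of positive measure. We call a set
$\Lam\subset\R^d$ \emph{orthogonal} for $\Omega$ if the functions
$e^{2\pi i\ip{\lam}{x}}$, $\lam\in\Lam$, are pairwise orthogonal in
$L^2(\Omega)$. If they also span this space, then $\Lam$ is a \emph{spectrum},
and $\Omega$ is said to be \emph{spectral}.

Fuglede \cite{Fug74} conjectured that the spectral sets are exactly the sets
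which tile $\R^d$ by translations. For convex bodies this is now a theorem of
Lev and Matolcsi \cite{LM22}, which followed the results in dimensions two
\cite{IKT03} and three \cite{GL16,GL17}. Without convexity the conjecture
fails. Tao \cite{Tao04} found a spectral set in $\R^5$ which does not tile,
the dimension was then lowered to three (see \cite{KM10}), and planar
counterexamples were recently announced by Zhang \cite{Zha26}. All these sets
are polytopes. So it remains to determine which tiling property, if any,
is forced by spectrality.

\subsection{}
By a \emph{polytope} we mean a finite union of $d$-dimensional simplices with
disjoint interiors. The vertices are arbitrary points of $\R^d$. We say that
$\Omega$ \emph{multi-tiles along a lattice} if there are a lattice
$\Gamma\subset\R^d$ of full rank and a positive integer $k$ such that
\begin{equation}\label{eq:multi}
\sum_{\gamma\in\Gamma}\1_\Omega(x-\gamma)=k\quad\text{a.e.}
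\end{equation}

Our main result says that for polytopes, the ``spectral implies tiling'' part
of Fuglede's conjecture is true up to multiplicity.

\begin{thm}\label{thm:main}
Every spectral polytope in $\R^d$ multi-tiles along a lattice.
\end{thm}

The counterexamples above show that one cannot require $k=1$.

For $d=1$ the theorem is known, since spectra on the line are periodic
\cite{BM11,IK13}. This route is closed in higher dimensions, where even the
square has non-periodic spectra. Kolountzakis and Papadimitrakis \cite{KP02}
showed that in a spectral polytope, the facets facing any given direction have
the same total area as those facing the opposite one. The closest earlier
result is due to Lev and Liu \cite{LL21}: a spectral polytope can be cut into
finitely many polytopes which can be translated to form a cube.

The conclusion of Theorem~\ref{thm:main} is strictly stronger. It implies
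such a dissection (see \cite{LL19}), whereas a generic centrally symmetric
octagon can be dissected into a square but does not multi-tile along any
lattice \cite{Bol94}. For polytopes with rational vertices the two properties
coincide, by the criterion in \cite{LL19}. The point of
Theorem~\ref{thm:main} is that no rational structure is assumed:
spectrality itself produces one.

\subsection{}
Completeness is used only through the density of the spectrum, and this leads
to a necessary and sufficient condition. Define
\[
D(\Omega):=\limsup_{R\to\infty}\,R^{-d}\max\big\{|\Lam| :
\Lam\subset[0,R]^d\text{ is orthogonal for }\Omega\big\}.
\]
This number is positive whenever $\Omega$ has an orthogonal set of positive
upper density.

\begin{thm}\label{thm:iff}
Let $\Omega\subset\R^d$ be a polytope or a convex body. The following are
equivalent:
\begin{enumerate}
\item[(i)] $D(\Omega)>0$;
\item[(ii)] some lattice of full rank is orthogonal for $\Omega$;
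\item[(iii)] $\Omega$ multi-tiles along a lattice.
\end{enumerate}
\end{thm}

The theorem also applies to products. Greenfeld and Lev \cite{GL16} proved
that the base of a spectral cylinder is spectral, and raised the question
whether the factors of every spectral product are spectral. This is true for
a convex factor \cite{KLM23}, but Somlai \cite{Som24} showed that it fails for
non-convex polytopes. Again a positive statement holds up to multiplicity.

\begin{corollary}\label{cor:prod}
Let $\Omega\subset\R^d$ be a polytope, and let $\Sigma\subset\R^{d'}$ be any
bounded set of positive measure. If $\Omega\times\Sigma$ is spectral, then
$\Omega$ multi-tiles along a lattice.
\end{corollary}

\subsection{}
The difficult implication is (i)$\Rightarrow$(ii). An orthogonal set may have
infinitely many local patterns, and parts of it may slide in various
directions, so it does not single out any lattice.

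We begin with weak limits, as in \cite{GL16,GL17}, and with the flag measures
of \cite{LL19,LL21}. They replace orthogonality by finitely many polynomial
equations on a complex torus. The points of the orthogonal set which lie near
a line then belong to an algebraic subvariety of this torus, which may be
curved.

The main step is to send all these varieties to infinity together, so that they
degenerate to varieties invariant under subtori. The multidimensional
Szemer\'edi theorem and Ax's theorem show that the subtori can be taken large
and mutually compatible. Degenerations of this kind are familiar from tropical
geometry \cite{BG84,KSZ92}, and the joint use of Ax's theorem and of behavior at
infinity is in the spirit of \cite{Zil02,Gal23}.

The outcome is a system of linear conditions (Lemma~\ref{lem:key}). The
lattice is then obtained from a $\Q$-linear projection of $\R$ onto $\Q$.


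\section{Flag measures}

From now until Section~\ref{sec:concl}, $\Omega$ is a polytope with a fixed
decomposition into simplices. We write $e(t)=e^{2\pi it}$, extend
$\ip{\cdot}{\cdot}$ bilinearly to $\C^d$, and put
$\hat\nu(\xi)=\int e(\ip{x}{\xi})\,d\nu(x)$ for $\xi\in\C^d$.

\subsection{}
A \emph{flag} is an orthonormal sequence $\Phi=(\theta_1,\dots,\theta_j)$ in
$\R^d$, $0\le j\le d$. Let $V_\Phi$ be its orthogonal complement. We attach to
$\Phi$ a formal sum
\[
\nu_\Phi=\sum_\sigma \pm\,\mathrm{Vol}_\sigma
\]
of volume measures on $(d-j)$-dimensional simplices parallel to $V_\Phi$.
For the empty flag we take the simplices of $\Omega$ with plus signs. If
$\theta\in V_\Phi$ is a unit vector, then $\nu_{\Phi,\theta}$ is obtained by
replacing each $\sigma$ with its facet having outer normal $\theta$, minus its
facet having outer normal $-\theta$. A facet which does not exist is omitted.

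Let $\FF$ be the finite set of non-empty flags whose sum has at least one term.
The divergence theorem gives
\begin{equation}\label{eq:div}
2\pi i\ip{v}{\xi}\,\hat\nu_\Phi(\xi)=\sum_\theta\ip{v}{\theta}\,
\hat\nu_{\Phi,\theta}(\xi),\qquad v\in V_\Phi,\ \xi\in\C^d,
\end{equation}
where one unit vector is taken from each pair $\pm\theta$ in $V_\Phi$. Define
\[
\ZZ:=\{\xi\in\C^d:\hat\nu_\Phi(\xi)=0\text{ for all }\Phi\in\FF\}.
\]

\subsection{}
Let $G\cong\Z^n$ be the group generated by the vertices of the simplices, and
let $A\subset G$ be the finite set of differences of vertices. For
$\xi\in\C^d$, and for a subspace $S\subset\R^d$, put
\[
N(\xi):=\{a\in A:\ip{a}{\xi}=0\},\qquad N(S):=A\cap S^\perp .
\]
For $N\subset A$, let $\FF(N)$ consist of those $\Phi\in\FF$ with
$V_\Phi\subset\spn N$.

We shall work in the vector space and the complex torus
\[
\fg:=\operatorname{Hom}(G,\C)\cong\C^n,\qquad
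\T:=\operatorname{Hom}(G,\C^*)\cong(\C^*)^n .
\]
The map $e:\fg\to\T$ has kernel $\fg_\Z=\operatorname{Hom}(G,\Z)$. A subspace
$\fs\subset\fg$ is \emph{rational} if it is spanned by elements of $\fg_\Z$;
in this case $e(\fs)$ is a subtorus. Each $a\in G$ defines a linear functional
$u\mapsto u(a)$ on $\fg$ and a character $z\mapsto z^a$ of $\T$. We identify
$\C^d$ with a subspace $L\subset\fg$, by $\xi(a)=\ip{a}{\xi}$. This subspace is
defined over $\R$, but in general it is not rational.

Choose a vertex $v_\sigma$ of each simplex $\sigma$. With the same terms and
signs as in $\nu_\Phi$, define
\[
E_\Phi(z):=\sum_\sigma\pm|\sigma|\,z^{v_\sigma}\quad(z\in\T),\qquad
f_\Phi(u):=\sum_\sigma\pm\int_\sigma e(u_\sigma(x))\,dx\quad(u\in\fg),
\]
where $u_\sigma$ is the affine function on $\sigma$ which agrees with $u$ at
the vertices. The function $f_\Phi$ is continuous. Since the edges of each
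$\sigma$ lie in $G\cap V_\Phi$, we have
\begin{align}
f_\Phi(\xi-k)&=\hat\nu_\Phi(\xi)&&\text{if $\xi\in L$, and $k\in\fg_\Z$
vanishes on $G\cap V_\Phi$},\label{eq:f1}\\
f_\Phi(u)&=E_\Phi(e(u))&&\text{if $u$ vanishes on $G\cap V_\Phi$}.\label{eq:f2}
\end{align}

\begin{lem}\label{lem:Z}
\quad
\begin{enumerate}
\item[(i)] The set $\ZZ$ is closed, and $\hat\1_\Omega$ vanishes on
$\ZZ\setminus\{0\}$. In particular, $\ZZ$ contains no non-zero subspace
of $\R^d$.
\item[(ii)] A point $\xi\in\C^d$ belongs to $\ZZ$ if and only if
$E_\Phi(e(\xi))=0$ for all $\Phi\in\FF(N(\xi))$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{eq:div} for the empty flag, and from
$\hat\1_\Omega(0)\ne0$.

For (ii), note that $V_\Phi$ is spanned by elements of $A$. Hence
$\Phi\in\FF(N(\xi))$ exactly when $\xi\perp V_\Phi$, and in this case
$\hat\nu_\Phi(\xi)=E_\Phi(e(\xi))$. For any other $\Phi$, \eqref{eq:div}
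expresses $\hat\nu_\Phi(\xi)$ through longer flags. The assertion follows by
descending induction on the length of $\Phi$.
\end{proof}


\section{Limits of orthogonal sets}

The orthogonal sets for $\Omega$ have a common separation constant. Hence they
form a compact metrizable space $\mathcal X$ with respect to weak convergence
(see \cite[Section 3]{GL16} for this notion; the empty set is included).

\begin{lem}\label{lem:limit}
If $D(\Omega)>0$, then there is a set $\Lam\subset\R^d$, uniformly discrete and
of positive upper density, such that $\Lam-\Lam\subset\ZZ$.
\end{lem}

\begin{proof}
Take orthogonal sets $\Lam_j\subset[0,R_j]^d$ with $R_j\to\infty$ and
$|\Lam_j|\ge\delta R_j^d$, where $\delta>0$. Consider the distribution of
$\Lam_j-x$, where $x$ is uniform in $[0,R_j]^d$. A limit of these distributions
is a translation-invariant probability measure on $\mathcal X$, with at least
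$\delta$ points per unit volume on average. By the ergodic theorem, the sets of
positive upper density have positive probability.

Let $\theta$ be one of the finitely many vectors occurring in the flags of
$\FF$. Apply Poincar\'e's recurrence theorem to the map
$(\Lam,z)\mapsto(\Lam-\theta,z\,e(\theta))$, where $z$ lies in the compact part
of $\T$. For almost every $\Lam$ we obtain integers $t_i\to\infty$ such that
\begin{equation}\label{eq:rec}
\Lam-t_i\theta\to\Lam,\qquad e(t_i\ip{a}{\theta})\to1\quad(a\in G).
\end{equation}
Fix a set $\Lam$ of positive upper density which has this property for all
these $\theta$.

We prove by induction on the length that the transform of every flag measure in
$\FF$ vanishes on $\Lam-\Lam$. Let $(\Phi,\theta)\in\FF$. Then $\hat\nu_\Phi$
vanishes on $(\Lam-\Lam)\setminus\{0\}$, by orthogonality if $\Phi$ is empty,
and by the inductive hypothesis otherwise. Given $\xi\in\Lam-\Lam$,
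\eqref{eq:rec} provides points $\xi_i=\xi+t_i\theta+o(1)$ in $\Lam-\Lam$. By
\eqref{eq:div} with $v=\theta$, for large $i$ we have
\[
\sum_{\theta'}\ip{\theta}{\theta'}\,\hat\nu_{\Phi,\theta'}(\xi_i)=0.
\]
If $\theta'\ne\pm\theta$, then the projection of $\xi_i$ on $V_{\Phi,\theta'}$
tends to infinity, so the corresponding term tends to zero. The remaining term
tends to $\hat\nu_{\Phi,\theta}(\xi)$, by \eqref{eq:rec}. Hence
$\hat\nu_{\Phi,\theta}(\xi)=0$.
\end{proof}


\section{Varieties and difference equations}

This section contains three lemmas which do not involve $\Omega$.

\subsection{}
Let $W'$ be a subvariety of $(\C^*)^s$, not necessarily closed. An \emph{arc}
in $W'$ is a holomorphic map from a punctured disc to $W'$ which is meromorphic
at the puncture. Its \emph{order} is the vector in $\Z^s$ formed by the orders
of its coordinates.

\begin{lem}\label{lem:arcs}
Let $W'\subset(\C^*)^s$ be smooth and irreducible. Let $\pi:\C^s\to\C^q$ be a
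linear map such that $\pi\circ\log$ has rank $q$ at some point of $W'$. Then
there are $w_1,\dots,w_q\in\Z^s$ such that the $\pi(w_j)$ form a basis of
$\C^q$, and every combination of the $w_j$ with positive integer coefficients
is the order of an arc in $W'$.
\end{lem}

\begin{proof}
We may assume that $q\ge1$. The wedge product $\omega$ of the components of
$\pi(d\log z)$ is a non-zero $q$-form on $W'$. Take a smooth projective
compactification of $W'$ whose boundary is a simple normal crossing divisor.
The form $\omega$ has logarithmic poles along the boundary.

We use the following facts from \cite[Sections 2.3 and 3.2]{Del71}. Global
logarithmic $q$-forms inject into $H^q(W',\C)$. Those whose $q$-fold residues
all vanish have classes of weight at most $2q-1$. Pull-back maps are strictly
compatible with the weight filtration. Now the class of $\omega$ comes from
$H^q((\C^*)^s,\C)$, which is pure of weight $2q$. Since $\omega\neq0$, it
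follows that some $q$-fold residue of $\omega$ is non-zero.

Choose a point where this residue is non-zero and exactly $q$ boundary
components meet, with local equations $t_1,\dots,t_q$. Near this point each
coordinate $z_i$ is a unit times $\prod_jt_j^{w_j(i)}$, and the residue equals
$\det(\pi(w_1),\dots,\pi(w_q))$ up to sign. The required arcs are given by
$t_j=t^{b_j}$, with the other local coordinates kept fixed.
\end{proof}

\subsection{}
We recall Ax's theorem \cite[Theorem 3]{Ax71}. If $y_1,\dots,y_k$ are
holomorphic germs which are linearly independent over $\Q$ modulo constants,
then the field generated by the $y_j$ and the $e(y_j)$ has transcendence degree
over $\C$ at least $k$ plus the generic rank of the Jacobian matrix of
$(y_1,\dots,y_k)$.

\begin{lem}\label{lem:ax}
Let $\LL_0\subset\LL$ be subspaces of $\C^s$, and let $W_0\subset(\C^*)^s$ be a
locally closed subvariety. Let $\CC$ be an irreducible component of the
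analytic set $\{\zeta\in\LL:e(\zeta)\in\overline{W_0}\}$. Assume that $e(\CC)$
meets $W_0$, and that the projection $\CC\to\LL/\LL_0$ is a submersion at some
smooth point. Let $\fs$ be the smallest rational subspace which contains a
translate of $\CC$. Then there is a subspace $\fw$ with
\[
\fs+\LL\subset\fw+\LL_0,
\]
such that the orders of arcs in $W_0$ which belong to $\fw$ are not covered by
finitely many proper subspaces of $\fw$.
\end{lem}

\begin{proof}
A translate of $\CC$ lies in $\fs\cap\LL$, so this space maps onto
$\LL/\LL_0$. Hence $\LL\subset\fs+\LL_0$, and
\[
\dim(\fs\cap\LL)=\dim(\fs\cap\LL_0)+\dim(\LL/\LL_0).
\]
Let $W$ be the Zariski closure of $e(\CC)$. It is irreducible and lies in a
coset of $e(\fs)$, and $W\cap W_0$ is open and dense in $W$. Ax's theorem, at a
smooth point of $\CC$, gives
\[
\dim W+\dim(\fs\cap\LL)\ge\dim\fs+\dim\CC .
\]

Put $q=\dim\fs-\dim(\fs\cap\LL_0)$. Near a general point $\zeta\in\CC$, the set
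$e^{-1}(W)\cap\LL$ coincides with $\CC$. Therefore
$e^{-1}(W)\cap(\zeta+\LL_0)$ has, at $\zeta$, dimension
\[
\dim\CC-\dim(\LL/\LL_0)\le\dim W-q .
\]
By semicontinuity of the dimension of fibers, the map $\log$ modulo $\LL_0$ has
rank $q$ at a general point of $W$. Apply Lemma~\ref{lem:arcs} to the smooth
part of $W\cap W_0$, with $\pi$ extending the projection
$\fs\to\fs/(\fs\cap\LL_0)$. Orders of arcs in $W$ lie in $\fs$, so
$\fw=\spn\{w_1,\dots,w_q\}$ is as required.
\end{proof}

\subsection{}
We write $[M]=\{1,\dots,M\}$.

\begin{lem}\label{lem:diff}
Given finitely many pairs $(a_i,p_i)\in\R^d\times\Z^m$, the following holds for
all large $M$. Suppose that $\varphi:[M]^m\to\R^d$ and the real numbers $c_i$
satisfy
\[
\ip{a_i}{\varphi(x+p_i)-\varphi(x)}=c_i\quad\text{whenever }x,\,x+p_i\in[M]^m.
\]
Then there is an additive map $\psi:\Z^m\to\R^d$ with $\ip{a_i}{\psi(p_i)}=c_i$
for all $i$.
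\end{lem}

\begin{proof}
We have to show that $\sum t_ic_i=0$ for each real relation
$\sum t_i\,a_i\otimes p_i=0$. It suffices to treat a basis of the relations, so
we fix one of them.

Let $T^p$ denote the shift by $p$. The completion of the ring $\R[\Z^m]$ at
$T=1$ is the power series ring $\R[[\partial_1,\dots,\partial_m]]$, where
$T^p=\exp\ip{p}{\partial}$. In this ring $\ip{p}{\partial}=(T^p-1)U_p$, with
$U_p$ a series of constant term $1$. Hence
$\sum t_iU_{p_i}(T^{p_i}-1)a_i=0$.

Completion is flat, so each relation among the vectors $(T^{p_i}-1)a_i$ with
power series coefficients is a combination of relations over $\R[\Z^m]$.
Taking constant terms, we find $g_i\in\R[\Z^m]$ with $g_i(1)=t_i$ and
$\sum g_i(T)(T^{p_i}-1)a_i=0$. If $M$ is large, this identity can be applied to
$\varphi$ at the center of the cube, and it gives $\sum t_ic_i=0$.
\end{proof}


\section{Limits of varieties}

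\subsection{}
Fix a non-zero vector $p\in\R^d$. Define the rational subspace
\[
\ft_p:=\{u\in\fg: u(a)=0\text{ whenever }a\in G,\ \ip{a}{p}=0\},
\]
and let $\ft_p(\R)$ be the set of its real points. For an additive function
$\chi$, we denote by $\chi[p]$ the element $a\mapsto\chi(\ip{a}{p})$ of $\fg$.
Thus $\ft_p(\R)$ consists of the elements $\chi[p]$, where $\chi:\R\to\R$ is
$\Q$-linear. By Kronecker's theorem, each ray $\{tp:t\ge t_0\}$ is dense in
$\ft_p(\R)$ modulo $\ft_p\cap\fg_\Z$.

We say that $I\subset A$ is \emph{good for $p$} if it has the following
property. Let $S\subset\R^d$ be any subspace such that for each $k\in\ft_p(\R)$
there is $\gamma\in S$ with $\ip{a}{\gamma}=k(a)$ for all $a\in I$. Then
\begin{equation}\label{eq:good}
\xi\in S,\quad N(\xi)=N(S),\quad\ip{I}{\xi}\subset\Z
\quad\Longrightarrow\quad\xi\in\ZZ .
\end{equation}

\subsection{}
Let $\fs\subset\fg$ be a rational subspace. We divide $N(p)$ into the set $N_0$
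of elements which vanish on $\fs$, and the set $N_1$ of the remaining ones.
Tangent spaces to subvarieties of $\T$ are regarded as subspaces of $\fg$.
A closed irreducible subvariety $Y\subset\T$ will be called
\emph{$(p,\fs)$-admissible} if
\begin{enumerate}
\item[(a)] $Y$ lies in a coset of $e(\fs)$;
\item[(b)] $E_\Phi(z/z')=0$ for all $z,z'\in Y$ and $\Phi\in\FF(N_0)$;
\item[(c)] for $z$ in a dense Zariski open subset of $Y$, no element of $N_1$
vanishes on the space $T_zY\cap(\ft_p+L)$.
\end{enumerate}
These conditions are invariant under translations of $Y$ in $\T$.

\begin{lem}\label{lem:degen}
Let $\fm\subset\fs$ be rational subspaces with $\fs+\ft_p\subset\fm+L$. Let
$Y_i\subset e(\fs)$ be $(p,\fs)$-admissible varieties of dimension $r$. Suppose
that they converge, locally in the Hausdorff sense, to an algebraic set
$Y\subset\T$ of pure dimension $r$ which contains $1$ and is invariant under
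$e(\fm)$. Put
\begin{align*}
K&:=\{(k,\gamma)\in\ft_p(\R)\times\R^d:\gamma-k\in\fm\},\\
I&:=\{a\in A:\ip{a}{\gamma}=k(a)\text{ for all }(k,\gamma)\in K\}.
\end{align*}
Then $I$ is good for $p$.
\end{lem}

\begin{proof}
Let $N$ be the set of $a\in A$ such that $\ip{a}{\gamma}=0$ for all
$(k,\gamma)\in K$. Since $(p,p)\in K$, we have $N\subset N(p)$. The main point
is to prove that
\begin{equation}\label{eq:split}
E_\Phi(e(\gamma-k))=0,\qquad(k,\gamma)\in K,\ \Phi\in\FF(N).
\end{equation}
This does not follow from (b) alone, as $N$ may be larger than $N_0$.

The space $K$ projects onto $\ft_p(\R)$, and adding a multiple of $(p,p)$ does
not change $\gamma-k$. By Kronecker's theorem and continuity, we may therefore
assume that $k\in\fg_\Z$. Put $u_0=\gamma-k\in\fm$.

\emph{Step 1.} Let $\widetilde Y$ and $\widetilde Y_i$ be the preimages of $Y$
and $Y_i$ in $\fs$, and let $\pi$ be the projection modulo $L$. The set
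$\widetilde Y$ is $\fm$-invariant, and $\fs=\fm+(\fs\cap L)$. So
$\widetilde Y\cap L$ has pure codimension $\dim\fs-r$ in $\fs\cap L$. Hence we
can write $\fs=V'\oplus V''$, where $V'\subset L$, $\dim V''=r$, and $0$ is
isolated in $\widetilde Y\cap V'$.

There are arbitrarily small products of balls $B=B'\times B''$, centered at
$0$, such that $\widetilde Y$ misses $\partial B'\times\overline{B''}$. For
large $i$ the set $\widetilde Y_i$ misses it too, and meets $B$. The projection
$\widetilde Y_i\cap B\to B''$ is then proper and finite, so it is onto. As
$\widetilde Y+u_0=\widetilde Y$, the same applies to $B+u_0$. Fix $i$ such that
\[
\pi(\widetilde Y_i\cap B)=\pi(B),\qquad
\pi(\widetilde Y_i\cap(B+u_0))=\pi(B+u_0).
\]
In particular $\pi:\widetilde Y_i\to\pi(\fs)$ is a submersion over a dense
Zariski open subset of $Y_i$. Choose a smooth point
$u'\in\widetilde Y_i\cap(B+u_0)$ at which it is a submersion and (c) holds. Then
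choose $u\in\widetilde Y_i\cap B$ with $u'-u\in u_0+L=-k+L$.

\emph{Step 2.} Let $\mathcal M$ be a small connected neighborhood of $u'$ in
$\widetilde Y_i\cap(u+\ft_p+L)$. It is a complex manifold, and $\pi$ maps it
submersively to $\pi(u+\ft_p)$. By (c), each $a\in N_1$ is non-constant
on $\mathcal M$.

Let $C$ be a bound for $|(u''-u)(a)|$, where $u''\in\mathcal M$ and $a\in A$.
Consider the vectors $k'\in\ft_p\cap\fg_\Z$ with $|k'(a)|>C$ for all
$a\in A\setminus N(p)$. By Kronecker's theorem their images are dense in
$\pi(\ft_p(\R))$, which is a real form of $\pi(\ft_p)$ and contains
$\pi(u-u')$. Consequently the points $u''\in\mathcal M$ such that
\[
h:=u''-u+k'\in L\quad\text{for one of these }k'
\]
form a set of uniqueness for holomorphic functions on $\mathcal M$. So we can
choose one of them with $\prod_{a\in N_1}(u''-u)(a)\ne0$.

If $a\in N(p)$ then $\ip{a}{h}=(u''-u)(a)$, which vanishes exactly when
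$a\in N_0$. If $a\notin N(p)$ then $\ip{a}{h}\ne0$, by the choice of $C$. Thus
$N(h)=N_0$. Since $e(h)=e(u'')/e(u)$, condition (b) and Lemma~\ref{lem:Z} give
$h\in\ZZ$.

Let $\Phi\in\FF(N)$. Then $V_\Phi$ is orthogonal to $p$ and to $\gamma$, so both
$k'$ and $u_0$ vanish on $G\cap V_\Phi$. By \eqref{eq:f1},
\[
f_\Phi(u''-u)=\hat\nu_\Phi(h)=0.
\]
Shrinking $B$ and $\mathcal M$ makes $u''-u$ tend to $u_0$. Hence
$f_\Phi(u_0)=0$, which by \eqref{eq:f2} is \eqref{eq:split}.

\emph{Step 3.} Two vertices define the same character on the vector space
$\{\gamma-k:(k,\gamma)\in K\}$ exactly when their difference is in $I$.
Distinct characters are linearly independent. So by \eqref{eq:split}, for
$\Phi\in\FF(N)$ the coefficients of $E_\Phi$ sum to zero over each such class
of vertices. Together with Lemma~\ref{lem:Z} this shows that
\begin{equation}\label{eq:pre}
\xi\in\R^d,\quad N(\xi)\subset N,\quad\ip{I}{\xi}\subset\Z
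\quad\Longrightarrow\quad\xi\in\ZZ .
\end{equation}

Now let $S$ and $\xi$ be as in the definition of a good set. For
$(k,\gamma)\in K$ there is $\gamma'\in S$ with $\gamma-\gamma'\perp I$. Hence
$N(S)\cap\spn I\subset N$. For a generic small vector $\eta\perp I$ we have
$N(\xi+\eta)=N(S)\cap\spn I$, so $\xi+\eta\in\ZZ$ by \eqref{eq:pre}. As $\ZZ$
is closed, $\xi\in\ZZ$.
\end{proof}


\section{Density and Linearization}

Our aim in this section is the following lemma.

\begin{lem}\label{lem:key}
Assume that $D(\Omega)>0$. Then one can choose for each non-zero $p\in\R^d$ a
set $I_p$, good for $p$, with the following property. For every $\Q$-linear map
$\chi:\R\to\R$ there is a $\Q$-linear map $\varphi:\R^d\to\R^d$ such that
\begin{equation}\label{eq:key}
\ip{a}{\varphi(p)}=\chi(\ip{a}{p}),\qquad p\ne0,\ a\in I_p .
\end{equation}
\end{lem}

\subsection{}
It is enough to prove this with $p$ restricted to a finite set
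$P\subset\R^d\setminus\{0\}$. Indeed, there are finitely many choices for each
$I_p$, so by Tychonoff's theorem one choice then works for all finite sets $P$.
The $\Q$-linear maps $\varphi$ correspond to the linear functionals on the real
vector space $\R^d\otimes_\Q\R^d$, and \eqref{eq:key} prescribes the values of
such a functional on the vectors $a\otimes p$. A system of this kind is
solvable if its finite subsystems are.

So we fix $P$, and identify the group it generates with $\Z^m$. A
\emph{$p$-line} is a coset of $\Z p$ in this group. Let $J\subset\R$ be the
group generated by the numbers $\ip{a}{x}$, where $a\in G$ and $x\in\Z^m$, and
let $t_1,\dots,t_l$ be a basis of $J$. Choose $\rho>0$ such that
$1,\rho t_1,\dots,\rho t_l$ are linearly independent over $\Q$. Choose
$\varepsilon>0$ with $2\varepsilon|a|<1$ for all $a\in A$.

\subsection{}
An \emph{array} is a sequence of sets $X_j\subset[R_j]^m$ and maps
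$\xi_j:X_j\to\R^d$, where $R_j\to\infty$ and $\inf_j|X_j|R_j^{-m}>0$, such that
\[
|\xi_j(x)-\rho x|\le\varepsilon,\qquad\xi_j(x)-\xi_j(x')\in\ZZ
\qquad(x,x'\in X_j).
\]
A \emph{subarray} is an array obtained by passing to a subsequence and to
subsets of the sets $X_j$.

Arrays exist. Indeed, let $\Lam$ be given by Lemma~\ref{lem:limit}. Averaging
shows that for each $R$, some translate of $\Lam$ comes within $\varepsilon$ of
$\rho x$ for a fixed positive proportion of the points $x\in[R]^m$.

We choose an array and rational subspaces $\fs_p$ $(p\in P)$ such that
$e\circ\xi_j$ maps each $p$-line of $X_j$ into a coset of $e(\fs_p)$, and such
that $\sum_p\dim\fs_p$ is as small as possible. Minimality has the following
consequence.
\begin{enumerate}
\item[$(*)$] If $a\in G$ does not vanish on $\fs_p$, then there is no subarray
in which $e(\ip{a}{\xi_j(x)})$ is constant on every $p$-line.
\end{enumerate}
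To see this, note that $\{z\in e(\fs_p):z^a=1\}$ is a finite union of cosets of
a smaller subtorus, and keep the most popular coset on each line.

\subsection{}\label{sec:lines}
We claim that, after passing to a subarray, there is a number $\Delta$ such
that for each $p\in P$, the image under $e\circ\xi_j$ of each $p$-line lies in
a $(p,\fs_p)$-admissible variety of degree at most $\Delta$.

We treat the vectors $p$ one after another. If $x,x'$ lie on one $p$-line and
$a\in N_0$, then $\ip{a}{\xi_j(x)-\xi_j(x')}$ is an integer of absolute value
less than $1$, so it is zero. By Lemma~\ref{lem:Z}, the equations in (b) hold
for all points $z,z'$ in the image of the line.

These equations are bilinear in the vectors $(z^v)_v$ and $(z'^{-v})_v$, where
$v$ runs over the vertices. Let $U$ and $U'$ be the spans of the vectors of
these two kinds which come from the line. Let $Y^0$ be the set of all $z$ in
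the relevant coset of $e(\fs_p)$ with $(z^v)_v\in U$ and $(z^{-v})_v\in U'$.
Then $Y^0$ contains the image of the line, satisfies (a) and (b), and belongs
to a fixed algebraic family.

By Noetherian induction in this family, $Y^0$ can be divided into boundedly
many smooth irreducible locally closed pieces $Y'$, taken from a fixed
constructible family, on each of which the dimensions of
\[
T_zY'\cap(\ft_p+L)\quad\text{and}\quad
T_zY'\cap(\ft_p+L)\cap\ker a\quad(a\in N_1)
\]
are constant. We keep the most popular piece on each line. Either its closure
is admissible, or some $a\in N_1$ vanishes on $T_zY'\cap(\ft_p+L)$ for all
$z\in Y'$.

Consider the second case. Every real multiple of $p$ is at a bounded distance
from $\ft_p\cap\fg_\Z$. So the image of the line through $x$ consists of points
$e(\rho x+u)$, where $u$ belongs to the set
\[
\{u\in\ft_p+L:\ |u|\le C,\ e(\rho x+u)\in Y'\}
\]
and $C$ is fixed. By the constant rank theorem, $u(a)$ is constant on each
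connected component of this set. These sets form a globally subanalytic family,
so the number of components is uniformly bounded \cite{vdD86}. Hence
$e(\ip{a}{\xi_j})$ takes boundedly many values on the line. By $(*)$, the lines
of the second kind contain $o(R_j^m)$ points in total. We discard them, and the
claim follows.

\subsection{}
Take $M$ so large that $[M]^m$ contains a pair $x,x+p$ for every $p\in P$, and
that Lemma~\ref{lem:diff} holds for every subset of $A\times P$.

Embed $\T$ in $\mathbb P^n$. The Chow forms of the subvarieties of degree at
most $\Delta$ lie in finitely many finite-dimensional representations of $\T$
(see \cite[Chapters 3 and 4]{GKZ94}). Let $\Theta\subset G$ be the finite set
of weights of these representations. By Gallai's theorem (the multidimensional
van der Waerden theorem), there is a cube $Q=[M']^m$ such that every coloring
of $Q$ with $2^{|\Theta||P|}$ colors has a monochromatic homothetic copy of
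$[M]^m$.

Let $\mathcal W\subset\T^Q$ be the set of configurations $(z_y)_{y\in Q}$ in
which, for every $p\in P$, the points of each $p$-line lie in one
$(p,\fs_p)$-admissible variety of degree at most $\Delta$. Conditions (a)--(c)
are constructible conditions on the Chow form, so $\mathcal W$ is constructible
by Chevalley's theorem. Define subspaces of $\fg^Q$ by
\[
\LL_0:=L^Q,\qquad
\LL:=\LL_0+\{(\chi[y])_{y\in Q}:\chi\in\operatorname{Hom}(J,\C)\}.
\]
Both are defined over $\R$.

\subsection{}
The multidimensional Szemer\'edi theorem \cite{FK78} states that a subset of
$[R]^m$ of fixed positive density contains a homothetic copy of $Q$ when $R$ is
large. By Varnavides' averaging argument \cite{Var59}, there is then $c>0$ such
that for large $j$, at least $cR_j^{m+1}$ pairs $(x,r)$, $1\le r\le R_j$,
satisfy $x+rQ\subset X_j$.

Define additive maps on $J$ by $\kappa_r(t_i)=\lfloor\rho rt_i\rfloor$ and
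$\chi_r(t)=\rho rt-\kappa_r(t)$. To each of these pairs we attach the point
$\zeta\in\fg^Q$ given by
\begin{align*}
\zeta_y&:=\xi_j(x+ry)-\rho x-\kappa_r[y]\\
&\phantom{:}=\chi_r[y]+\big(\xi_j(x+ry)-\rho(x+ry)\big).
\end{align*}
The first expression and Section~\ref{sec:lines} show that
$e(\zeta)\in\mathcal W$. The second one shows that $\zeta$ lies in a fixed
compact subset of $\LL$.

The set $\mathcal W$ is a finite union of locally closed varieties, and a
compact set meets only finitely many components of an analytic set. Hence there
are a locally closed $W_0\subset\mathcal W$, a component $\CC$ of
$\{\zeta\in\LL:e(\zeta)\in\overline{W_0}\}$ and a constant $c'>0$, such that
for infinitely many $j$,
\begin{equation}\label{eq:many}
\text{at least $c'R_j^{m+1}$ pairs $(x,r)$ give $\zeta\in\CC$ and
$e(\zeta)\in W_0$.}
\end{equation}
Let $\fs$ be the smallest rational subspace containing a translate of $\CC$.
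We draw two conclusions from \eqref{eq:many}.

\emph{The projection $\CC\to\LL/\LL_0$ is a submersion at some smooth point.}
The integers $r$ occurring in \eqref{eq:many} have positive upper density.
By Weyl's theorem the vectors $(\chi_r(t_1),\dots,\chi_r(t_l))$, $r\ge1$, are
equidistributed in the unit cube. So the closure of the set of those $\chi_r$
which occur has positive measure. By compactness, the image of $\CC$ contains a
set of positive measure in the real form of $\LL/\LL_0$. But if the generic
rank were not full, the image would be covered by countably many complex
submanifolds of positive codimension (see \cite[Section 3.8]{Chi89}), each of
which meets the real form in a null set.

\emph{If $y\ne y'$ lie on one $p$-line of $Q$, then the map
$\zeta\mapsto\zeta_y-\zeta_{y'}$ sends $\fs$ onto $\fs_p$.}
By (a) and the connectedness of $\CC$, the image is a rational subspace of
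$\fs_p$. If it is proper, there is $a\in G$, not vanishing on $\fs_p$, such
that $(\zeta_y-\zeta_{y'})(a)$ is constant on $\CC$. By \eqref{eq:many}, there
are then at least $c'R_j^{m+1}$ pairs of points on common $p$-lines of $X_j$ at
which the values of $e(\ip{a}{\xi_j})$ have one fixed ratio. On a given line,
the number of such pairs is at most $R_j$ times the size of the largest level
set of this function. So the largest level sets form a subarray, contrary
to $(*)$.

\subsection{}
By the first conclusion Lemma~\ref{lem:ax} applies. Let $\fw$ be the subspace
it provides, so that
\begin{equation}\label{eq:trans}
\fs+\LL\subset\fw+\LL_0 .
\end{equation}

Take an arc in $W_0$ whose order $w$ belongs to $\fw$, and points $z^{(i)}$ of
the arc whose parameters tend to the puncture. For each $i$, each $p\in P$ and
each $p$-line $\ell$ of $Q$, choose an admissible variety $Y^{(i)}_{p,\ell}$ as
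in the definition of $\mathcal W$. For $y\in\ell$ consider the translate
\[
Y^{(i)}_{p,y}:=Y^{(i)}_{p,\ell}\big/z^{(i)}_y .
\]
It is admissible, contains $1$, and lies in $e(\fs_p)$.

Pass to a subsequence along which, for all $p$ and $y$, the dimension and the
degree are constant, and the Chow forms converge projectively. Each limit is
the Chow form of an effective cycle of the same dimension, and the closures of
the varieties converge to the support of this cycle. Let
$\Theta_{p,y}\subset\Theta$ be the set of weights which occur in the limit
form, and put
\[
\fm_{p,y}:=\{u\in\fs_p:u(\alpha)=u(\beta)\text{ for all }
\alpha,\beta\in\Theta_{p,y}\}.
\]
The limit form is an eigenvector for $e(\fm_{p,y})$, so the limit cycle is
invariant under this subtorus.

Suppose that $y,y'$ lie on one $p$-line and that
$\Theta_{p,y}=\Theta_{p,y'}$. The two sequences of Chow forms differ by the
action of $z^{(i)}_y/z^{(i)}_{y'}$. Comparing their components of weights
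$\alpha,\beta\in\Theta_{p,y}$, we see that
$|(z^{(i)}_y/z^{(i)}_{y'})^{\alpha-\beta}|$ has a finite non-zero limit. So this
function has order zero along the arc. Also $w_y-w_{y'}\in\fs_p$ by (a). Hence
\begin{equation}\label{eq:w}
w_y-w_{y'}\in\fm_{p,y}.
\end{equation}

Color each $y\in Q$ by the tuple $(\Theta_{p,y})_{p\in P}$, and choose a
monochromatic cube $Q'=y_0+b\,[M]^m$. There are finitely many possibilities for
this cube and its color. By Lemma~\ref{lem:ax}, one of them occurs for a set of
orders $w$ which spans $\fw$. Fix it, and write $\fm_p$ for the common value of
$\fm_{p,y}$, $y\in Q'$. By linearity, \eqref{eq:w} gives
\begin{equation}\label{eq:allw}
w_{y+bp}-w_y\in\fm_p,\qquad w\in\fw,\quad y,\,y+bp\in Q'.
\end{equation}

\subsection{}
We can now finish the proof of Lemma~\ref{lem:key}. Let $\chi:\R\to\R$ be
$\Q$-linear. By \eqref{eq:trans} there are $\phi_y\in L$ with
$(\phi_y-\chi[y])_{y\in Q}\in\fw$. Put
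$\varphi(x)=b^{-1}\operatorname{Re}\phi_{y_0+bx}$. As $\fm_p$ is rational,
\eqref{eq:allw} yields
\begin{equation}\label{eq:incr}
\varphi(x+p)-\varphi(x)-\chi[p]\in\fm_p,\qquad x,\,x+p\in[M]^m .
\end{equation}
In particular $\ft_p\subset\fm_p+L$. Moreover, the map
$\zeta\mapsto\zeta_{y+bp}-\zeta_y$ sends $\fs$ onto $\fs_p$, so
\eqref{eq:trans} and \eqref{eq:allw} give $\fs_p\subset\fm_p+L$.

Hence Lemma~\ref{lem:degen} applies to the varieties $Y^{(i)}_{p,y}$, for
$y\in Q'$ and any arc which produces our cube and color. Let $I_p$ be the good
set that it provides. By \eqref{eq:incr} and the definition of $I_p$,
\[
\ip{a}{\varphi(x+p)-\varphi(x)}=\chi(\ip{a}{p}),\qquad a\in I_p,\quad
x,\,x+p\in[M]^m .
\]
Lemma~\ref{lem:diff} replaces $\varphi$ by an additive map on $\Z^m$. Any
$\Q$-linear extension of this map to $\R^d$ satisfies \eqref{eq:key} for
$p\in P$. \qed


\section{Construction of the lattice}

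Assume that $D(\Omega)>0$, and fix sets $I_p$ as in Lemma~\ref{lem:key}. Let
$\mathcal E$ be the set of all pairs $(\chi,\varphi)$ of $\Q$-linear maps which
satisfy \eqref{eq:key}. We call a subspace $S\subset\R^d$ \emph{invariant} if
$\varphi(S)\subset S$ for all these pairs. We let $\chi$ act on vectors
coordinatewise.

\subsection{}
The next lemma describes $\ZZ$ inside an invariant subspace.

\begin{lem}\label{lem:inv}
Let $S\ne\{0\}$ be invariant. Then there are a surjective linear map
$b_S:S\to\R^k$, where $k\ge1$, and finitely many proper invariant subspaces of
$S$, called its children, such that:
\begin{enumerate}
\item[(i)] $b_S\circ\varphi=\chi\circ b_S$ on $S$, for all
$(\chi,\varphi)\in\mathcal E$;
\item[(ii)] if $\xi\in S$, $b_S(\xi)\in\Z^k$, and $\xi$ lies in no child of
$S$, then $\xi\in\ZZ$.
\end{enumerate}
\end{lem}

\begin{proof}
For $I\subset A$, let $S_I$ be the set of $\xi\in S$ such that
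$\ip{a}{\varphi(\xi)}=\chi(\ip{a}{\xi})$ for all $a\in I$ and
$(\chi,\varphi)\in\mathcal E$. It is a vector space over $\Q$. Each non-zero
$p\in S$ belongs to $S_{I_p}$, and a vector space over $\Q$ is not a finite
union of proper subspaces. Hence $S=S_I$, where $I=I_p$ for some $p\in S$.
The vectors $\varphi(p)\in S$ show that $S$ satisfies the hypothesis in the
definition of a good set. So \eqref{eq:good} holds.

Let $b_1,\dots,b_k$ be a basis of the group of functionals on $S$ generated by
$I$, and put $b_S=(b_1,\dots,b_k)$. Then (i) holds. If $k=0$, then
\eqref{eq:good} would give $S\subset\ZZ$, contrary to Lemma~\ref{lem:Z}.

Suppose that $\sum c_jb_j=0$ on $S$, with real $c_j$. Choose $\xi\in S$ such
that the numbers $b_j(\xi)$ are linearly independent over $\Q$. By (i) we have
$\sum c_j\chi(b_j(\xi))=0$ for every $\chi$, so all $c_j$ vanish. Thus $b_S$ is
surjective.

Each $a\in A\setminus N(S)$ which is orthogonal to $\ker b_S$ induces a
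non-zero functional on $\R^k$. Let $U_a$ be the span of the integer points in
its kernel. The children of $S$ are the subspaces $b_S^{-1}(U_a)$. They are
invariant by (i), since $\chi$ preserves every rational subspace of $\R^k$.

If $\xi$ is as in (ii), then no $a\in A\setminus N(S)$ vanishes identically on
$\xi+\ker b_S$. So \eqref{eq:good} applies to a dense subset of this affine
space, and $\xi\in\ZZ$ because $\ZZ$ is closed.
\end{proof}

\subsection{}
It remains to meet all these integrality conditions at once.

\begin{lem}\label{lem:lattice}
If $D(\Omega)>0$, then $\ZZ$ contains a lattice of full rank in $\R^d$.
\end{lem}

\begin{proof}
Put $S_0=\R^d$ and $S_{i+1}=\ker b_{S_i}$. This is a strictly decreasing chain
of invariant subspaces, which ends with $\{0\}$.

Let $\chi$ be a $\Q$-linear projection of $\R$ onto $\Q$, and take $\varphi$
with $(\chi,\varphi)\in\mathcal E$. On each quotient
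$S_i/S_{i+1}\cong\R^{k_i}$ the map $\varphi$ acts as $\chi$. Since
$\chi^2=\chi$, it follows that $(\varphi^2-\varphi)^d=0$. Choose $f\in\Q[t]$
such that $f\equiv0$ modulo $t^d$ and $f\equiv1$ modulo $(t-1)^d$. Then
$\psi=f(\varphi)$ is idempotent, while $f(\chi)=\chi$. Hence $\psi$ preserves
each invariant subspace $S\neq\{0\}$, and
\begin{equation}\label{eq:psi}
b_S\circ\psi=\chi\circ b_S\quad\text{on }S.
\end{equation}

Let $V=\psi(\R^d)$. We have $V\cap S=\psi(S)$, so by \eqref{eq:psi} the map
$b_S$ sends $V\cap S$ onto the set of rational vectors. Applying this to the
chain $S_i$, we see that $V$ has a basis over $\Q$ which is also a basis of
$\R^d$ over $\R$. Let $\Lam_0$ be the lattice generated by this basis.

Let $\mathcal S$ be the finite family consisting of $\R^d$, its children, their
children, and so on. For each non-zero $S\in\mathcal S$, the group
$b_S(\Lam_0\cap S)$ is finitely generated and consists of rational vectors.
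After replacing $\Lam_0$ by an integer multiple of itself, we may assume that
all these vectors are integral.

Given a non-zero $\xi\in\Lam_0$, choose a minimal $S\in\mathcal S$ containing
it. Then $\xi$ lies in no child of $S$, so $\xi\in\ZZ$ by Lemma~\ref{lem:inv}.
Finally, $0\in\ZZ$ by Lemma~\ref{lem:limit}.
\end{proof}


\section{Conclusion of Theorems \ref{thm:main} and \ref{thm:iff}}
\label{sec:concl}

\subsection{}
Convex bodies are reduced to polytopes by a variant of the weak tiling
argument of \cite{LM22}.

\begin{lem}\label{lem:convex}
A convex body $\Omega$ with $D(\Omega)>0$ is a polytope.
\end{lem}

\begin{proof}
We may assume that $d\ge2$. Take sets $\Lam_j$ as in the proof of
Lemma~\ref{lem:limit}, and let
\[
d\mu_j(t)=|\Lam_j|^{-1}\Big|\sum_{\lam\in\Lam_j}e(\ip{\lam}{t})\Big|^2dt .
\]
Orthogonality gives $\mu_j(x-\Omega)=|\Omega|$ for all $x$. The mass of $\mu_j$
in the ball of radius $1/R_j$ about the origin is bounded away from zero. Hence
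a vague limit $\mu$ of these measures satisfies
\[
\int\1_{\Omega+t}(x)\,d\mu(t)=|\Omega|\quad\text{a.e.},\qquad
c:=\mu(\{0\})>0 .
\]
By rescaling and dominated convergence, this identity remains true when the
sets $\Omega+t$ are replaced by their tangent cones $C_t$ at any fixed point
$x$. Here $C_t$ is empty if $x\notin\Omega+t$.

Let $x\in\partial\Omega$ have a unique outer unit normal $\theta$. Let $T_x$ be
the set of $t$ for which $x\in\partial(\Omega+t)$ and $-\theta$ is an outer
normal there. If a cone $C_t$ lies in neither of the half-spaces bounded by
$\theta^\perp$, then $\partial C_t\cap\theta^\perp$ is a null set in
$\theta^\perp$. By Fubini's theorem, some $v\in\theta^\perp$ is outside
$\partial C_t$ for $\mu$-almost all such $t$.

We pass to tangent cones again, now at $v$. The cones just considered
contribute a constant $c_1$. On the side $\ip{\cdot}{\theta}<0$ the term $t=0$
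adds $c$, so $|\Omega|\ge c_1+c$. On the other side only $T_x$ can add
anything, so $|\Omega|\le c_1+\mu(T_x)$. Thus $\mu(T_x)\ge c$.

Let $x'$ be another such point, with normal $\theta'$, and suppose that
$t\in T_x\cap T_{x'}$. The supporting hyperplane at $x'$ separates $\Omega$ from
$\Omega+t$, so it contains their common point $x$, and hence $\theta'=\theta$.
All the sets $T_x$ lie in $\Omega-\Omega$, so only finitely many normals occur.
A convex body is the intersection of its supporting half-spaces at the points
with a unique normal. Therefore $\Omega$ is a polytope.
\end{proof}

\subsection{}
We prove Theorem~\ref{thm:iff}. The Fourier coefficients of the periodic
function in \eqref{eq:multi} are, up to a constant factor, the values of
$\hat\1_\Omega$ on the dual lattice $\Gamma^*$. So \eqref{eq:multi} holds for
some $k$ if and only if $\Gamma^*$ is orthogonal for $\Omega$. This shows that
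(ii) and (iii) are equivalent, and (ii) clearly implies (i).

Assume (i). By Lemma~\ref{lem:convex} we may suppose that $\Omega$ is a
polytope. The lattice given by Lemma~\ref{lem:lattice} is then orthogonal for
$\Omega$, by Lemma~\ref{lem:Z}. So (ii) holds.

A spectrum has positive density (see \cite[Section 3]{Kol04}). Hence
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:iff}.

\subsection{}
To prove Corollary~\ref{cor:prod}, let $\Lam$ be a spectrum for
$\Omega\times\Sigma$. Choose $\eta>0$ such that $\hat\1_\Sigma$ has no zeros in
$[-\eta,\eta]^{d'}$. Since $\Lam$ has positive density, there is $\delta>0$
such that for every large $R$ we can find a cube $B\subset\R^{d'}$ of side
$\eta$ with
\[
|\Lam\cap([0,R]^d\times B)|\ge\delta R^d .
\]
The first coordinates of these points are distinct and form an orthogonal set
for $\Omega$. Thus $D(\Omega)>0$, and Theorem~\ref{thm:iff} applies.


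\section{Remark}

The proof gives no bound on the multiplicity $k$ in \eqref{eq:multi}. It also
relies on the finiteness of the set of faces, which is what makes the equations
in Lemma~\ref{lem:Z} algebraic. We do not know whether every bounded measurable
spectral set in $\R^d$, $d\ge2$, multi-tiles along a lattice.


\end{document}
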